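\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{model}{Model}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\mx}{\mathbf{X}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
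\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vZ}{\mathbf{Z}}
\newcommand{\vl}{\boldsymbol{\ell}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\vze}{\boldsymbol{\zeta}}
\newcommand{\vth}{\boldsymbol{\theta}}
\newcommand{\vths}{\vth^\star}
\newcommand{\vhth}{\widehat{\vth}}
\newcommand{\hL}{\widehat{L}}

\title{The Minimax Rate of Linear Functionals in Sparse Regression,\\ Design by Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-sparse signal $\vths\in\R^d$ is observed through a given matrix $\mx$, in Gaussian noise of level $\sigma$. How accurately can one estimate a coordinate of $\vths$, or any other linear functional $\ip{\vl}{\vths}$? We answer this question up to constant factors, separately for each design and each functional. If $\mx$ has restricted isometry constant $k^{-\Omega(1)}$, or satisfies a correlated analog of this condition, and $k\ge\mathrm{polylog}(d)$, then the minimax error is of order
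\[
\sigma\cdot\min_{\vw}\big\{\norm{\vw}_2+k\norm{\vl-\mx^\top\vw}_{\Psi,k}\big\},
\]
where $\norm{\cdot}_{\Psi,k}$ is an Orlicz norm generated by $\Psi(s)=\exp(s^2-s^{-2})$. Such a formula was previously known for orthogonal designs. The rate is attained by a nonlinear form of debiasing, which can improve on the guarantee of the debiased Lasso by a logarithmic factor. Our lower bound method applies to arbitrary matrices, and shows that the debiased Lasso is optimal up to one logarithm for every functional and every design satisfying the compatibility condition. As applications, we find the minimax rates of dense functionals, single coefficients, and $\ell_\infty$ recovery conditionally on a Gaussian design, on both sides of $k=\sqrt d$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

We study sparse recovery, where a $k$-sparse signal $\vths\in\R^d$ is to be learned from a measurement matrix $\mx\in\R^{n\times d}$ and observations $\vy=\mx\vths+\vxi$. If error is measured in $\ell_2$, all good designs are alike: under the restricted isometry property (RIP) and Gaussian noise of level $\sigma$, the minimax error is of order $\sigma\sqrt{k\log(d/k)}$. Many tasks, however, concern individual features. Variable selection calls for small error in every coordinate, and a confidence interval for an effect or a prediction calls for small error in one linear functional.

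For these tasks the picture is more delicate. Chen, Li, Tian and Zhu \cite{CLTZ26} showed that optimal $\ell_\infty$ recovery from a random design takes $\approx k\log d$ measurements if the signal and noise are oblivious to $\mx$, and $\gtrsim k^2$ if both may depend on it. They ask for a characterization of the statistical complexity of $\ell_\infty$ recovery, and leave open the partially-adaptive model, in which only the noise is independent of $\mx$. That model contains the classical \emph{fixed-design} setting: a matrix is given, the noise is Gaussian, and the guarantee must hold for every sparse signal.

In the fixed-design setting, the debiased Lasso \cite{ZZ14,vdGBRD14,JM14} supplies upper bounds. The lower bounds usually quoted alongside it \cite{CG17,JM18} perturb the unknown covariance of a random design, so they do not describe any particular matrix. Sharp rates for all functionals are known when the design is orthogonal \cite{CCT17,XH25}, which requires $n\ge d$. We therefore ask:
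\begin{center}
\emph{Given the matrix $\mx$, how well can each linear functional of a sparse signal be estimated?}
\end{center}
Our answer has three parts.

\paragraph{A convex formula for a nonconvex problem.} Over a convex parameter set, the minimax error of a linear functional is a modulus of continuity, and is certified by a pair of hypotheses \cite{Don94}. Over sparse vectors, pairs of hypotheses can be off by a polynomial factor. We show that the minimax error is nevertheless the modulus of an explicit convex body, an Orlicz ball, which depends on neither the design nor the functional.

\paragraph{Nonlinear debiasing.} A linear statistic $\ip{\vw}{\vy}$ only sees the part of a functional that lies in the row space of $\mx$. We estimate the remainder by applying carefully chosen nonlinear functions to the debiased coordinates. This attains the formula.

\paragraph{Simulating dense signals by sparse ones.} Adding a dense vector $\vv$ to one random sparse signal can produce almost the same observations as a second random sparse signal. The proof exchanges one nonzero entry at a time, and it works for any matrix. Taking $\vv$ near the kernel of $\mx$ gives the matching lower bound.

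\subsection{Problem statements}

\begin{model}[Fixed design]\label{model:fixed}
The matrix $\mx\in\R^{n\times d}$, the sparsity $k\in[d]$, and $\sigma>0$ are known. We observe $\vy=\mx\vths+\vxi$, where $\vxi\sim\Nor(\mathbf 0,\sigma^2\id_n)$ and $\vths$ is an unknown vector with at most $k$ nonzero entries.
\end{model}

\begin{problem}[Functional estimation]
For $\vl\in\R^d$, let $\Risk_k(\mx,\vl)$ be the infimum of all $r$ for which some, possibly randomized, estimator $\hL(\vy)$ has $\Pr[|\hL-\ip{\vl}{\vths}|\le r]\ge\frac34$ for every $k$-sparse $\vths$. Determine $\Risk_k(\mx,\vl)$.
\end{problem}

\begin{problem}[$\ell_\infty$ recovery]
Define $\Risk_k^\infty(\mx)$ in the same way with the loss $\norm{\vhth-\vths}_\infty$. Determine $\Risk_k^\infty(\mx)$.
\end{problem}

Thus $\Risk_k(\mx,\vl)$ is the smallest half-length of a fixed-length confidence interval for $\ip{\vl}{\vths}$. Our sharpest result concerns the following designs. We write $\norm{\ma}_{\op,s}$ for the largest operator norm of a submatrix formed by at most $s$ columns of $\ma$.

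\begin{definition}[Regular design]\label{def:regular}
Let $\kappa\ge1$ and $\gamma\in(0,1]$. We call $\mx$ \emph{$(k,\kappa,\gamma)$-regular} if there is $\mU\in\R^{n\times d}$ with
\[
\norm{\mx}_{\op,3k}\le\kappa,\qquad \norm{\mU}_{\op,3k}\le\kappa,\qquad \norm{[\mU^\top\mx-\id_d]_{S\times T}}_{\op}\le k^{-\gamma}\ \text{ whenever }|S|,|T|\le3k.
\]
\end{definition}

Every $(k^{-\gamma},6k)$-RIP matrix is regular, with $\mU=\mx$ and $\kappa=2$. The usual random ensembles, including those with correlated columns, are regular once $n\ge k^{1+3\gamma}$ and $\log d\le k^{\gamma/8}$ (Section~\ref{ssec:prelim}). Since $\gamma$ may be arbitrarily small, $n$ may be far below $k^2$.

\begin{definition}[Orlicz modulus]\label{def:modulus}
Let $\Psi(s):=\exp(s^2-s^{-2})$, with $\Psi(0):=0$. For $q>0$, define
\[
\norm{\vg}_{\Psi,q}:=\inf\Big\{\lambda>0:\sum_{j\in[d]}\Psi\Big(\frac{g_j}{\lambda}\Big)\le q^2\Big\},\qquad
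\omega_k(\mx,\vl):=\min_{\vw\in\R^n}\big\{\norm{\vw}_2+k\norm{\vl-\mx^\top\vw}_{\Psi,k}\big\}.
\]
\end{definition}

The function $\Psi$ is convex, so $\norm{\cdot}_{\Psi,q}$ is a norm and $\omega_k$ is the value of a convex program.

\subsection{Our results}

\paragraph{The minimax rate.} Our main theorem solves the functional estimation problem for all regular designs.

\begin{theorem}[informal, see Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:main}
Let $\mx$ be $(k,\kappa,\gamma)$-regular and let $\log d\le k^{\gamma/8}$. Then for every $\vl\in\R^d$,
\[
\Risk_k(\mx,\vl)\asymp\sigma\,\omega_k(\mx,\vl),
\]
with constants depending only on $\kappa$ and $\gamma$.
\end{theorem}

The function $\Psi$ comes from a scalar problem. Suppose that we observe $z\sim\Nor(t,1)$ and want to estimate $s\cdot t$ with bias $O(1)$ for every $t$. Suppose also that the mean of the estimator must be flat near $t=0$, so that small interference from other coordinates has no effect. For small $s$, one thresholds at $\approx1/s$, and the variance at $t=0$ is $\exp(-\Theta(s^{-2}))$. For large $s$, one must deconvolve the noise up to frequency $\approx s$, and the variance is $\exp(\Theta(s^2))$. Summing over coordinates with $s=|g_j|$, the bias is $O(k)$ by sparsity and the variance is roughly $\sum_j\Psi(g_j)$. The norm $\norm{\cdot}_{\Psi,k}$ balances these two terms.

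\paragraph{Arbitrary designs.} Without regularity, we lose one logarithm. Let
\[
\omega^{\infty}_B(\mx,\vl):=\min_{\vw\in\R^n}\big\{\norm{\vw}_2+B\norm{\vl-\mx^\top\vw}_\infty\big\}.
\]
This is the bias--variance tradeoff optimized by the debiased Lasso.

\begin{theorem}[informal, see Theorem~\ref{thm:all}]\label{thm:all-informal}
Let $\mx$ be any matrix with columns of norm at most $1$, and let $\phi$ be its compatibility constant. For every $\vl\in\R^d$,
\[
\sigma\,\omega^\infty_{k/\sqrt{\log k}}(\mx,\vl)\lesssim\Risk_k(\mx,\vl)\lesssim\sigma\,\omega^\infty_{k\sqrt{\log d}/\phi^2}(\mx,\vl).
\]
The upper bound is attained by the debiased Lasso, which is therefore within a factor $O(\phi^{-2}\log d)$ of optimal on every instance.
\end{theorem}

\paragraph{Explicit rates.} The formula can be evaluated in closed form in several cases. For every regular design, and every sign vector $\vl$ that is far from its row space, Corollary~\ref{cor:dense} gives
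\begin{equation}\label{eq:dense}
\Risk_k(\mx,\vl)\asymp\sigma k\sqrt{\frac{\log(e+d/k^2)}{\log(e+k^2/d)}}.
\end{equation}
This is $\sigma k\sqrt{\log d}$ when $d=k^3$, and $\sigma k/\sqrt{\log k}$ when $d=k^{3/2}$. Both sides of Theorem~\ref{thm:all-informal} are therefore attained. For coordinates of a Gaussian design we obtain the following.

\begin{theorem}[informal, see Theorem~\ref{thm:gaussian}]
Let $\mx$ have i.i.d.\ $\Nor(0,\frac1n)$ entries, with $k^{1+\Omega(1)}\le n\le\frac d2$ and $k\ge\mathrm{polylog}(d)$. Define
\begin{equation}\label{eq:Lambda}
\Lambda_k:=\log\frac{ed}{k^2}\ \text{ if }d\ge k^2,\qquad \Lambda_k:=\sqrt{\frac{\log(ed/n)}{\log(ek^2/n)}}\ \text{ if }d<k^2.
\end{equation}
For most $\mx$, every coordinate has minimax error $\asymp\sigma(1+k\Lambda_k/\sqrt n)$. Unless $d$ is within a polylogarithmic factor of $k^2$, also $\Risk_k^\infty(\mx)\asymp\sigma(\sqrt{\log d}+k\Lambda_k/\sqrt n)$.
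\end{theorem}

\paragraph{What remains open.} All our results assume Gaussian noise, with $\sigma$ and $k$ known. When $n\approx k\log d$, the RIP constant is not polynomially small, and we only have Theorem~\ref{thm:all-informal}. For the $\ell_\infty$ risk of a Gaussian design with $d$ close to $k^2$, our bounds differ by a factor $\log\log d$.

\subsection{Related work}

\textbf{$\ell_\infty$ sparse recovery.} Guarantees in $\ell_\infty$ for the Lasso and the Dantzig selector were proved under incoherence and related conditions \cite{Lou08,YZ10}. Juditsky and Nemirovski \cite{JN11} obtained them from contrast vectors $\vw_i$ with $\norm{\ve_i-\mx^\top\vw_i}_\infty\lesssim1/k$, and showed that this verifiable condition requires $k\lesssim\sqrt n$ unless $\mx$ is nearly square. The program $\omega^\infty_B$ and its dual form appear in their work, in constrained form. The quadratic lower bound of \cite{CLTZ26} uses two hypotheses and noise chosen as a function of $\mx$.

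\textbf{Debiasing and its limits.} The debiased Lasso is due to \cite{ZZ14,vdGBRD14,JM14}. For Gaussian designs with known covariance and an oblivious signal, it works far beyond $k\approx\sqrt n$ \cite{JM18,BZ22}. With unknown covariance, lower bounds were given by \cite{CG17,JM18}, and recently for general functionals by \cite{XH26}. These are statements about random designs, and \cite{CG17,XH26} assume that $k$ is polynomially smaller than $\sqrt d$. For a fixed design, \cite{AKK20} give near-optimal intervals when the nuisance coefficients obey a convex constraint, such as an $\ell_1$ bound, building on \cite{Don94}. Lower bounds over an $\ell_1$ ball do not automatically apply to sparse signals. Section~\ref{sec:lower} provides this transfer.

\textbf{Functionals in the sequence model.} For $\mx=\id_d$, the sum of a sparse vector was studied in \cite{CL04}, and its sharp rate $\sigma k\sqrt{\log(1+d/k^2)}$ is due to \cite{CCT17}. Xie and Huang \cite{XH25} found the sharp rate for every $\vl$. This is the closest predecessor of Theorem~\ref{thm:main}, and we follow it in using thresholds inversely proportional to the loadings. When $\mx=\id_d$, large loadings can always be absorbed into $\vw$, so the factor $e^{s^2}$ in $\Psi$ plays no role.

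\textbf{Moment matching and Fourier estimators.} Unbiased estimation of trigonometric approximations, and the dual construction of priors with matching moments, go back to \cite{LNS99}; see also \cite{CL11}, and \cite{PW19} for a general duality theory with independent observations. The scalar phenomenon behind our factor $1/\sqrt{\log k}$ is known from the estimation of the null distribution in multiple testing \cite{CJ10,KG24}. The location version of that problem corresponds to $\mx=\id_d-\frac1d\mathbf 1\mathbf 1^\top$ and $\vl=\mathbf 1$, where \eqref{eq:dense} agrees with the known rate. Our contribution is to make these scalar tools work for an underdetermined design, where the coordinates cannot be observed separately, and to identify the resulting rate.

\section{Preliminaries}

\subsection{Notation}

Vectors and matrices are boldface. The columns of $\mx$ and $\ma$ are $\vx_j$ and $\va_j$, and $\ve_j$ is a standard basis vector. For a tensor, $\norm{\cdot}_2$ is the Euclidean norm of its entries. The map $H_k$ keeps the $k$ entries of a vector that are largest in magnitude. We write $Z$ and $\vZ$ for a standard Gaussian scalar and vector, and $\norm{\cdot}_{L^p}$ for the $L^p$ norm of a random variable. A signed measure $\mu$ has total variation norm $\norm{\mu}$, and on $\R$ it has moments $m_r(\mu):=\int t^r\,d\mu(t)$.

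The constants $c,C>0$, and those hidden in $\lesssim$ and $\asymp$, depend only on $\kappa$ and $\gamma$. They are universal in statements that involve neither. Throughout, we assume that $k\ge256$ exceeds a sufficiently large constant of the same kind.

\subsection{Sparse recovery preliminaries}\label{ssec:prelim}

\textbf{Restricted isometries.} We say that $\mx$ is $(\epsilon,s)$-RIP if $\norm{[\mx^\top\mx-\id_d]_{S\times S}}_\op\le\epsilon$ whenever $|S|\le s$.

\begin{proposition}[Theorem 9.2, \cite{FR13}]\label{prop:rip}
A matrix with i.i.d.\ $\Nor(0,\frac1n)$ entries is $(\epsilon,s)$-RIP with probability at least $1-\delta$ if $n\ge C\epsilon^{-2}(s\log\frac{ed}{s}+\log\frac2\delta)$.
\end{proposition}

So a Gaussian matrix $\mg$ is regular with high probability if $n\ge k^{1+3\gamma}$ and $\log d\le k^{\gamma/8}$. The same holds for sub-Gaussian matrices and subsampled bounded orthonormal systems \cite[Chapters 9 and 12]{FR13}. If $\boldsymbol\Sigma$ has spectrum bounded above and below, then $\mx=\mg\boldsymbol\Sigma^{1/2}$ is regular with $\mU=\mg\boldsymbol\Sigma^{-1/2}$, by the same union bound over subspaces of dimension $6k$.

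An underdetermined design is far from orthogonal, but high tensor powers of its columns behave as if they were. Both of our bounds use this fact.

\begin{lemma}\label{lem:tensor}
If $\norm{\ma}_{\op,k}\le1$, then for all $r\ge2$ and $\vc\in\R^d$,
\[
\Big\lVert\sum_jc_j\va_j^{\otimes r}\Big\rVert_2^2\le\norm{\vc}_2^2+k^{-r/2}\norm{\vc}_1^2.
\]
\end{lemma}
\begin{proof}
The left side is $\sum_{i,j}c_ic_jG_{ij}^r$, where $\mg=\ma^\top\ma$. The terms with $|G_{ij}|\le k^{-1/2}$ contribute at most $k^{-r/2}\norm{\vc}_1^2$. Any $k$ entries in a row of $\mg$ have sum of squares at most $1$. Hence each row has fewer than $k$ remaining entries, and their values $|G_{ij}|^r$ sum to at most $1$. As $|c_ic_j|\le\frac12(c_i^2+c_j^2)$, these terms contribute at most $\norm{\vc}_2^2$.
\end{proof}

\textbf{The Orlicz norm.} We will use the bounds $e^{-1/s^2}\le\Psi(s)\le e^{s^2}$, the value $\Psi(1)=1$, and the identity
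\begin{equation}\label{eq:Psiprime}
s\Psi'(s)=2(s^2+s^{-2})\Psi(s).
\end{equation}

\begin{lemma}\label{lem:Psi}
The function $\Psi$ is even, smooth and convex. Moreover:
\begin{enumerate}
\item[(a)] If $\Psi(s)\le T$ and $T\ge1$, then $s^2\le1+\log T$. Hence $\norm{\vg}_\infty\le\sqrt{1+2\log k}\,\norm{\vg}_{\Psi,k}$.
\item[(b)] For $A\ge1$, we have $\norm{\vg}_{\Psi,k/A}\le(1+\log A)\norm{\vg}_{\Psi,k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Psi''/\Psi=4s^2+2+8s^{-2}+4s^{-6}-6s^{-4}>0$, since $8s^{-2}+4s^{-6}\ge2\sqrt{32}s^{-4}$. Part (a) holds since $\log\Psi(s)\ge s^2-1$ for $|s|\ge1$. For (b), let $a=1+\log A$. Then
\[
\log\Psi(s)-\log\Psi(s/a)=s^2(1-a^{-2})+s^{-2}(a^2-1)\ge2(a-a^{-1})\ge2\log A.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dual}
For any norm $N$ on $\R^d$ with dual norm $N^*$,
\[
\min_{\vw}\big\{\norm{\vw}_2+N(\vl-\mx^\top\vw)\big\}=\max\big\{\ip{\vl}{\vv}:\norm{\mx\vv}_2\le1,\ N^*(\vv)\le1\big\}.
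\]
\end{lemma}
\begin{proof}
Give $\R^n\times\R^d$ the norm $\max\{\norm{\cdot}_2,N^*(\cdot)\}$. The right side is the norm of the functional $(\mx\vv,\vv)\mapsto\ip{\vl}{\vv}$ on the graph of $\mx$. Its extensions to the whole space are the pairs $(\vw,\vl-\mx^\top\vw)$, so the claim is the Hahn--Banach theorem.
\end{proof}

\section{Nonlinear Debiasing}\label{sec:upper}

In this section we prove the upper bound in Theorem~\ref{thm:main}. Throughout, $\mx$ is $(k,\kappa,\gamma)$-regular and $\log d\le k^{\gamma/8}$. We rescale $\vy$ and $\vths$ so that $\sigma=1/(\sqrt2\kappa)$. We also write $\ma:=\mU/\kappa$, so that $\norm{\ma}_{\op,3k}\le1$.

Given $\vw\in\R^n$ and an integer confidence parameter $p\in[2,2\log d]$, we decompose
\begin{equation}\label{eq:decomp}
\vl=\mx^\top\vw+\lambda\vg,\qquad\text{where }\lambda:=\norm{\vl-\mx^\top\vw}_{\Psi,k/p^3}\ \text{ and }\ Q:=\sum_j\Psi(g_j)\le\frac{k^2}{p^6}.
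\end{equation}
The first part is estimated by $\ip{\vw}{\vy}$. Algorithm~\ref{alg:main} estimates the second part in three phases.
\begin{enumerate}
\item It splits the data into two independent copies, and computes a warm start from the first by iterative hard thresholding \cite{BD09}.
\item It uses the second copy to form a noisy estimate $z_j$ of each coordinate of the residual signal.
\item It applies to each $z_j$ a function $f_j$, defined in Section~\ref{ssec:corrections}, and sums the results.
\end{enumerate}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\mathsf{NonlinearDebias}(\mx,\mU,\vy,k,\vw,\lambda,\vg)$}\label{alg:main}
Draw $\vxi'\sim\Nor(\mathbf 0,\sigma^2\id_n)$, and set $\vy^{(1)}\gets\vy+\vxi'$ and $\vy^{(2)}\gets\vy-\vxi'$\;
$\vhth\gets\mathbf 0$\;
\For{$\lceil\log_2(2+\norm{\mU^\top\vy^{(1)}}_2)\rceil$ iterations}{
$\vhth\gets H_k\big(\vhth+\mU^\top(\vy^{(1)}-\mx\vhth)\big)$\;
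}
$\vz\gets\mU^\top(\vy^{(2)}-\mx\vhth)$\;
\Return{$\hL\gets\ip{\vw}{\vy}+\lambda\ip{\vg}{\vhth}+\lambda\sum_jg_jf_j(z_j)$}
\end{algorithm}

The vectors $\vze':=\mU^\top(\vxi+\vxi')$ and $\vze:=\mU^\top(\vxi-\vxi')$ are independent, and each has the law of $\ma^\top\vZ$. In particular, $\vhth$ is independent of $\vze$.

\subsection{Helper technical lemmas}

The warm start has the usual $\ell_2$ guarantee.

\begin{lemma}\label{lem:iht}
With probability at least $1-2d^{-3}$, the final iterate satisfies $\norm{\vhth-\vths}_2\le C\sqrt{k\log d}$.
\end{lemma}
\begin{proof}
Let $\vth$ be an iterate, let $\vv:=\vths+(\id_d-\mU^\top\mx)(\vth-\vths)+\vze'$, and let $\vth^+=H_k(\vv)$ be the next iterate. Put $T:=\supp(\vth^+)\cup\supp(\vths)$. Since $\vth^+$ is a best $k$-sparse approximation to $\vv$, we have $\norm{(\vv-\vth^+)_T}_2\le\norm{(\vv-\vths)_T}_2$. As $k^{-\gamma}\le\frac14$,
\[
\norm{\vth^+-\vths}_2\le2\norm{(\vv-\vths)_T}_2\le\tfrac12\norm{\vth-\vths}_2+2\sqrt{2k}\norm{\vze'}_\infty.
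\]
Restricting $\mU^\top\vy^{(1)}$ to $\supp(\vths)$ gives $\frac34\norm{\vths}_2\le\norm{\mU^\top\vy^{(1)}}_2+\sqrt k\norm{\vze'}_\infty$. The final error is therefore at most $2+8\sqrt k\norm{\vze'}_\infty$. Finally, $\norm{\vze'}_\infty\le3\sqrt{\log d}$ with the stated probability.
\end{proof}

The coordinates of $\vze$ are dependent. The next lemma shows that they exceed given thresholds about as rarely as independent variables would.

\begin{lemma}\label{lem:exceed}
Let $I\subseteq[d]$, let $\tau_j\ge1$ for $j\in I$, and put $q:=\sum_{j\in I}2e^{-\tau_j^2/2}$.
\begin{enumerate}
\item[(a)] The count $W:=|\{j\in I:|\zeta_j|\ge\tau_j\}|$ has $\norm{W}_{L^p}\le p+q$ for every positive integer $p\le k$.
\item[(b)] With probability at least $1-e^{q-k}$, the set $T^*:=\{j\in I:|\zeta_j|>\tau_j+1\}$ satisfies $|T^*|<k$ and $\sum_{j\in T^*}(|\zeta_j|-\tau_j)<k$.
\end{enumerate}
\end{lemma}
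\begin{proof}
Let $q_j:=2e^{-\tau_j^2/2}$ and let $T\subseteq I$ have size at most $k$. For any choice of signs, $\sum_{j\in T}\pm\tau_j\zeta_j$ is a centered Gaussian with variance at most $\sum_{j\in T}\tau_j^2$. The exponential Markov inequality and a union bound over signs give
\begin{equation}\label{eq:chernoff}
\Pr\Big[\sum_{j\in T}\tau_j(|\zeta_j|-\tau_j)\ge x\Big]\le e^{-x}\prod_{j\in T}q_j.
\end{equation}
For (a), expand $\E W^p$ as a sum over $p$-tuples of indices. By \eqref{eq:chernoff} with $x=0$, each tuple contributes at most the product of $q_j$ over its distinct indices. Each successive index either repeats one of at most $p$ earlier ones, or is new and has total weight at most $q$. So $\E W^p\le(p+q)^p$.

For (b), sum \eqref{eq:chernoff} with $x=k$ over all $T$. Except with probability $e^{-k}\prod_j(1+q_j)\le e^{q-k}$, every $T\subseteq T^*$ of size at most $k$ has $\sum_{j\in T}(|\zeta_j|-\tau_j)<k$. Each summand exceeds $1$, so $|T^*|<k$, and we may take $T=T^*$.
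\end{proof}

We also need a higher-order concentration inequality. It follows from six applications of the Maurey--Pisier inequality \cite{Pis86}. It is also a special case of the theorem cited below, since each tensor norm appearing there is at most the Euclidean one.

\begin{proposition}[Theorem 1.2, \cite{AW15}]\label{prop:aw}
Let $M:\R^n\to\R$ be smooth, with bounded derivatives of orders $1$ through $6$. For $p\ge2$,
\[
\norm{M(\vZ)-\E M(\vZ)}_{L^p}\le C\sum_{r=1}^5p^{r/2}\norm{\E\nabla^rM(\vZ)}_2+Cp^3\big\lVert\norm{\nabla^6M(\vZ)}_2\big\rVert_{L^p}.
\]
\end{proposition}

\subsection{Scalar corrections}\label{ssec:corrections}

Fix a smooth $\psi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\tau>0$, define the smoothed soft threshold
\[
\eta_\tau(z):=\mathrm{sign}(z)\,(|z|-\tau)\,\psi(|z|-\tau).
\]
It is odd, vanishes on $[-\tau,\tau]$, and satisfies $|\eta_\tau(z)-z|\le\tau+1$. Each of its derivatives is bounded uniformly in $\tau$. Let $m:=2+\lceil4/\gamma\rceil$.

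\begin{lemma}\label{lem:scalar}
For every $s>0$ and $\varsigma\in[0,1]$ there is a smooth $f:\R\to\R$ with bounded derivatives such that, writing $F(t):=\E f(t+\varsigma Z)$:
\begin{enumerate}
\item[(a)] $s|F(t)-t|\le C$ for all $t$.
\item[(b)] $F^{(r)}(0)=0$ for $0\le r\le2m$, and $\norm{F^{(r)}}_\infty\le C(1+s)^r$ for $1\le r\le2m+1$.
\item[(c)] $s^2f^{(6)}(z)^2\le C\Psi(s)+C\,\ind\{s<1\text{ and }|z|>2+3/s\}$ for all $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each odd $r<2m$, choose $\rho_r(t)=\sum_{i=1}^mc_{r,i}\sin(it/m)$ so that $\rho_r^{(r')}(0)=\ind\{r=r'\}$ for all odd $r'<2m$. The coefficients solve a Vandermonde system and depend only on $m$. For a finite sum of sines $\rho$, let $\mathcal D\rho$ be obtained by multiplying each term of frequency $\alpha$ by $e^{\varsigma^2\alpha^2/2}$. Then $\E(\mathcal D\rho)(t+\varsigma Z)=\rho(t)$. All functions below are odd, so their even derivatives vanish at $0$.

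\textbf{Case $s\ge1$.} Let $\rho(t):=\frac2s\rho_1(st/2)$ and $f(z):=z-(\mathcal D\rho)(z)$. Then $F(t)=t-\rho(t)$, which gives (a) and (b). All frequencies are at most $s/2$, so $s^2f^{(6)}(z)^2\le Cs^{12}e^{s^2/4}\le C\Psi(s)$.

\textbf{Case $s<1$.} Let $\eta:=\eta_{2+3/s}$, $F_0(t):=\E\eta(t+\varsigma Z)$, and $\beta_r:=F_0^{(r)}(0)$. For $1\le r<2m$,
\[
|\beta_r|\le C\,\Pr[|Z|>3/s]\le C\Psi(s)\le C.
\]
Let $\rho:=\sum_{r<2m\text{ odd}}\beta_r\rho_r$ and $f:=\eta-\mathcal D\rho$, so that $F=F_0-\rho$. Part (a) follows from $|F_0(t)-t|\le3+3/s$, and (b) holds by construction. The frequencies of $\rho$ are at most $1$, so $|f^{(6)}(z)|\le C\,\ind\{|z|>2+3/s\}+C\Psi(s)$. This gives (c).
\end{proof}

We can now specify the functions in Algorithm~\ref{alg:main}. Coordinates with $g_j=0$ are ignored. For the others, let
\[
s_j:=|g_j|,\qquad\tau_j:=3/s_j,\qquad J:=\{j:\Psi(s_j)\ge1/k\}.
\]
For $j\in J$, let $f_j$ and $F_j$ be given by Lemma~\ref{lem:scalar} with $s=s_j$ and $\varsigma=\norm{\va_j}_2$. For $j\notin J$, let $f_j:=\eta_{\tau_j+2}$. By \eqref{eq:decomp} and Lemma~\ref{lem:Psi},
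\begin{equation}\label{eq:sizes}
|J|\le k^3,\qquad s_j\le\sqrt{1+2\log k},\qquad 2e^{-\tau_j^2/2}\le2\Psi(s_j)^4.
\end{equation}

\subsection{Summing the corrections}

Condition on a warm start satisfying Lemma~\ref{lem:iht}. The residual $\vh:=\vths-\vhth$ is $2k$-sparse, and
\[
\vz=\vh+\vb+\vze,\qquad\text{where }\vb:=(\mU^\top\mx-\id_d)\vh.
\]
Let $S$ consist of $\supp(\vh)$ and the indices of the $k$ largest $|b_j|$, so that $|S|\le3k$. Regularity gives $\norm{\vb_S}_2\le Ck^{-\gamma}\sqrt{k\log d}\le k^{(1-\gamma)/2}$. Hence
\begin{equation}\label{eq:b}
\norm{\vb_S}_1\le2k^{1-\gamma/2},\qquad\text{and}\qquad h_j=0,\quad|b_j|\le k^{-\gamma/2}\quad\text{for }j\notin S.
\end{equation}
Our goal is to show that $\sum_jg_j(f_j(z_j)-h_j)=O(k)$. We begin with the smallest loadings.

\begin{lemma}\label{lem:light}
With probability at least $1-e^{1-k}$, we have $\sum_{j\notin J}s_j|f_j(z_j)-h_j|\le Ck$.
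\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:exceed}(b) to the indices outside $J$. By \eqref{eq:sizes}, $q\le2k^{-3}Q\le1$. If $j\notin S\cup T^*$, then $h_j=0$ and $|z_j|\le\tau_j+2$, so the $j$th term vanishes. For the fewer than $4k$ other indices, we use $s_j<1$ and $s_j\tau_j=3$ to get
\[
s_j|f_j(z_j)-h_j|\le s_j(\tau_j+3+|b_j|+|\zeta_j|)\le10+|b_j|+(|\zeta_j|-\tau_j)\ind\{j\in T^*\}.
\]
The claim follows by summing, using \eqref{eq:b} and Lemma~\ref{lem:exceed}(b).
\end{proof}

For the other loadings we need cancellation between coordinates. The flatness of $F_j$ removes the low-order terms, and the high-order terms are nearly orthogonal by Lemma~\ref{lem:tensor}.

\begin{lemma}\label{lem:heavy}
With probability at least $1-e^{-2p}$, we have $|\sum_{j\in J}g_j(f_j(z_j)-h_j)|\le Ck$.
\end{lemma}
\begin{proof}
Let $t_j:=h_j+b_j$ and $M(\vZ):=\sum_{j\in J}g_jf_j(t_j+\ip{\va_j}{\vZ})$, which has the law of $\sum_{j\in J}g_jf_j(z_j)$. For $r\ge0$,
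\[
\E\nabla^rM=\sum_{j\in J}g_jF_j^{(r)}(t_j)\,\va_j^{\otimes r}.
\]
For $j\in J\setminus S$ and $0\le r\le5$, Taylor's theorem and Lemma~\ref{lem:scalar}(b) give $|F_j^{(r)}(t_j)|\le C(1+s_j)^{2m+1}|t_j|^{2m-4}$. By \eqref{eq:b} and the choice of $m$, we have $|t_j|^{2m-4}\le k^{-4}$. Using \eqref{eq:sizes},
\begin{equation}\label{eq:offS}
\sum_{j\in J\setminus S}s_j|F_j^{(r)}(t_j)|\le Ck^{-1}(\log k)^{m+1}\le C\qquad\text{for }0\le r\le5.
\end{equation}

\textbf{The mean.} By \eqref{eq:offS} with $r=0$, Lemma~\ref{lem:scalar}(a), \eqref{eq:sizes} and \eqref{eq:b},
\[
\Big|\E M-\sum_{j\in J}g_jh_j\Big|\le C+\sum_{j\in J\cap S}s_j\big(|F_j(t_j)-t_j|+|b_j|\big)\le Ck.
\]

\textbf{Derivatives of orders $1$ through $5$.} If $\vc$ is supported on $S$, then $\norm{\sum_jc_j\va_j^{\otimes r}}_2\le2\norm{\vc}_2$. For $r=1$ this follows from $\norm{\ma}_{\op,3k}\le1$, and for $r\ge2$ it follows from Lemma~\ref{lem:tensor}. Together with \eqref{eq:offS} and Lemma~\ref{lem:scalar}(b), this gives
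\[
\norm{\E\nabla^rM}_2\le C\sqrt k\log^3k\qquad\text{for }1\le r\le5.
\]

\textbf{The sixth derivative.} Since $|J|\le k^3$, every $\vc$ supported on $J$ has $k^{-3}\norm{\vc}_1^2\le\norm{\vc}_2^2$. Write $\zeta_j=\ip{\va_j}{\vZ}$, and let $W$ count the $j\in J$ with $s_j<1$ and $|\zeta_j|\ge\tau_j$. Lemma~\ref{lem:tensor}, Lemma~\ref{lem:scalar}(c) and \eqref{eq:b} give
\[
\norm{\nabla^6M}_2^2\le2\sum_{j\in J}s_j^2f_j^{(6)}(t_j+\zeta_j)^2\le C(Q+|S|+W).
\]
By Lemma~\ref{lem:exceed}(a) and \eqref{eq:sizes}, $\norm{W}_{L^p}\le p+2Q$. So the $L^p$ norm of $\norm{\nabla^6M}_2$ is at most $C\sqrt{Q+k}$.

We now apply Proposition~\ref{prop:aw}. Since $Q\le k^2/p^6$ and $p\le2k^{1/8}$,
\[
\norm{M-\E M}_{L^p}\le Cp^{5/2}\sqrt k\log^3k+Cp^3\sqrt{Q+k}\le Ck.
\]
Markov's inequality at $e^2$ times this bound finishes the proof.
\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
Let $\mx$ be $(k,\kappa,\gamma)$-regular, let $\log d\le k^{\gamma/8}$, and let $p\in[2,2\log d]$ be an integer. Under Model~\ref{model:fixed}, for all $\vl\in\R^d$ and $\vw\in\R^n$, the output of Algorithm~\ref{alg:main} satisfies
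\[
|\hL-\ip{\vl}{\vths}|\le C\sigma\Big(\sqrt p\,\norm{\vw}_2+k\norm{\vl-\mx^\top\vw}_{\Psi,k/p^3}\Big)
\]
with probability at least $1-e^{-p}$. In particular, $\Risk_k(\mx,\vl)\le C\sigma\,\omega_k(\mx,\vl)$.
\end{theorem}
\begin{proof}
By \eqref{eq:decomp}, the error equals $\ip{\vw}{\vxi}+\lambda\sum_jg_j(f_j(z_j)-h_j)$. The first term is at most $2\sigma\sqrt p\norm{\vw}_2$ in magnitude, except with probability $2e^{-2p}$. The second is at most $C\lambda k$ by Lemmas~\ref{lem:iht}, \ref{lem:light} and~\ref{lem:heavy}. The total failure probability is at most $3e^{-2p}+2d^{-3}+e^{1-k}\le e^{-p}$. Undoing the rescaling gives the first claim. For the second, take $p=2$ and use Lemma~\ref{lem:Psi}(b).
\end{proof}

Given $\mU$, the estimator requires a constant-factor solution of one convex program, logarithmically many matrix--vector products, and $O(d)$ one-dimensional Gaussian integrals.

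\section{Lower Bounds by Sparse Simulation}\label{sec:lower}

In this section we set $\sigma=1$. By Lemma~\ref{lem:dual}, the value $\omega_k(\mx,\vl)$ equals $\ip{\vl}{\vv}$ for a vector $\vv$ with $\norm{\mx\vv}_2\le1$. If $\vv$ were sparse, comparing the hypotheses $\mathbf 0$ and $\vv$ would finish the proof. It is typically dense, so we simulate it with sparse vectors. Section~\ref{ssec:sim} reduces this task to choosing a signed measure for each coordinate, Section~\ref{ssec:measures} constructs the measures, and the last two subsections apply them.

\subsection{Simulating a dense shift}\label{ssec:sim}

Call a compactly supported signed measure $\mu$ on $\R$ \emph{admissible} if $m_0(\mu)=0$ and $m_1(\mu)=1$. For a matrix $\ma$ with $d$ columns, a vector $\vv\in\R^d$, and admissible $\mu_1,\dots,\mu_d$, define
\begin{equation}\label{eq:Vchi}
V:=\sum_j|v_j|\norm{\mu_j},\qquad\chi^2:=\sum_{r\ge2}\frac1{r!}\Big\lVert\sum_jv_jm_r(\mu_j)\va_j^{\otimes r}\Big\rVert_2^2.
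\end{equation}
The first quantity is the sparsity that the simulation consumes, and the second controls its error.

\begin{lemma}\label{lem:sim}
If $V\le k$, there are random $k$-sparse vectors $\vth^+$ and $\vth^-$, independent of $\vZ$, such that
\[
D_{\mathrm{TV}}\big(\ma\vth^++\vZ,\ \ma(\vth^-+\vv)+\vZ\big)\le\frac12\Big(\chi+\frac{\norm{\ma\vv}_2^2}{k}+\frac{V\norm{\ma\vv}_2}{k}\Big).
\]
\end{lemma}
\begin{proof}
Place the measure $v_j\mu_j$ on the $j$th coordinate axis of $\R^d$, and let $\nu$ be the sum of these measures. Then $\nu$ has total mass $0$, mean $\int\vh\,d\nu(\vh)=\vv$, and $\norm{\nu}\le V$. Its positive and negative parts $\nu^\pm$ have a common mass $\epsilon k$, where $\epsilon\le\frac V{2k}$. Thus
\[
\pi^\pm:=(1-\epsilon)\delta_{\mathbf 0}+\tfrac1k\nu^\pm
\]
are probability distributions on $1$-sparse vectors. Let $\vth^\pm$ be the sum of $k$ independent draws from $\pi^\pm$.

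\textbf{One draw.} Let $\varphi$ be the standard Gaussian density. For a signed measure $\rho$, let $(\mathcal K\rho)(\vz):=\int\varphi(\vz-\ma\vh)\,d\rho(\vh)$. The functions $E_{\vb}(\vz):=\exp(\ip{\vz}{\vb}-\frac12\norm{\vb}_2^2)-1-\ip{\vz}{\vb}$ satisfy
\[
\E[E_{\vb}(\vZ)E_{\vb'}(\vZ)]=e^{\ip{\vb}{\vb'}}-1-\ip{\vb}{\vb'}=\sum_{r\ge2}\frac{\ip{\vb}{\vb'}^r}{r!}.
\]
Hence $(\mathcal K\nu)(\vz)/\varphi(\vz)-\ip{\vz}{\ma\vv}=\int E_{\ma\vh}(\vz)\,d\nu(\vh)$ has norm exactly $\chi$ in $L^2(\varphi)$. Write $\norm{\cdot}_1$ for the Lebesgue $L^1$ norm of a function, and let $\vb:=\ma\vv/k$. By Cauchy--Schwarz,
\[
\big\lVert\tfrac1k\mathcal K\nu-\ip{\cdot}{\vb}\varphi\big\rVert_1\le\frac\chi k.
\]
Let $(\Delta f)(\vz):=f(\vz-\vb)-f(\vz)$. Taylor's formula gives $\norm{\Delta\varphi}_1\le\norm{\vb}_2$ and $\norm{\Delta\varphi-\ip{\cdot}{\vb}\varphi}_1\le\norm{\vb}_2^2$. The first bound implies $\norm{\Delta\mathcal K\rho}_1\le\norm{\rho}\norm{\vb}_2$ for every $\rho$.

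Now let $\vh^\pm\sim\pi^\pm$. The densities of $\ma\vh^++\vZ$ and $\ma\vh^-+\vb+\vZ$ differ by
\[
\mathcal K\pi^+-\mathcal K\pi^--\Delta\mathcal K\pi^-=\tfrac1k\mathcal K\nu-\Delta\varphi-\Delta\mathcal K(\pi^--\delta_{\mathbf 0}).
\]
Since $\norm{\pi^--\delta_{\mathbf 0}}\le2\epsilon\le V/k$, their total variation distance is at most $\frac12(\frac\chi k+\norm{\vb}_2^2+\frac Vk\norm{\vb}_2)$.

\textbf{All draws.} In the sum $\sum_{i=1}^k\ma\vh_i^++\vZ$, replace $\ma\vh_i^+$ by $\ma\vh_i^-+\vb$, one index at a time. At each step the other $k-1$ summands are independent of $\vZ$ and of the summand being replaced, so adding them cannot increase total variation. The triangle inequality over the $k$ steps gives the claim.
\end{proof}

To deduce a lower bound, one would usually prove that $\ip{\vl}{\vth^\pm}$ concentrates. We avoid this step by appending the functional to the design as an extra row.

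\begin{lemma}\label{lem:reduction}
Let $R>\Risk_k(\mx,\vl)$, and let $\ma$ be $\mx$ with the row $\vl^\top/(2R)$ appended. Then $\norm{\ma\vh}_2\le2\norm{\mx\vh}_2$ for all $k$-sparse $\vh$. Moreover, for all $\vv\in\R^d$ and all admissible $\mu_1,\dots,\mu_d$, with $V$ and $\chi$ as in \eqref{eq:Vchi},
\[
\ip{\vl}{\vv}\le448R\cdot\max\Big\{\norm{\mx\vv}_2,\ \frac Vk,\ \chi\Big\}.
\]
\end{lemma}
\begin{proof}
Let $\hL$ have error at most $R$ with probability at least $\frac34$ on every $k$-sparse signal. Recall that shifting a standard Gaussian by $\vb$ changes its law by at most $0.4\norm{\vb}_2$ in total variation. Suppose that a $k$-sparse $\vh$ has $\norm{\mx\vh}_2\le1$ and $|\ip{\vl}{\vh}|>2R$. Then the event $|\hL|\le R$ has probability at least $\frac34$ under the signal $\mathbf 0$ and at most $\frac14$ under $\vh$, which is impossible. By homogeneity, $|\ip{\vl}{\vh}|\le2R\norm{\mx\vh}_2$ for all $k$-sparse $\vh$, and the first claim follows.

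Suppose that the second claim fails. Both sides are homogeneous in $\vv$, so we may assume that $\ip{\vl}{\vv}=14R$ and that the maximum is less than $\frac1{32}$. Then $\ma\vv=(\mx\vv,7)$ has norm at most $8$. As $k\ge256$, the distance in Lemma~\ref{lem:sim} is at most $\frac12(\frac1{32}+\frac14+\frac14)<0.27$.

For $(\vy,u)\in\R^n\times\R$, consider the event $\mathcal E:=\{|u-\hL(\vy)/(2R)|\le3\}$. If $(\vy,u)=\ma\vth+\vZ$ with $\vth$ being $k$-sparse, then
\[
\Pr[\mathcal E]\ge\tfrac34-\Pr[|Z|>2.5]\ge0.73.
\]
This applies to both $\vth^+$ and $\vth^-$. Adding $7$ to $u$ moves every point of $\mathcal E$ out of $\mathcal E$, so under $\ma\vth^-+(\mathbf 0,7)+\vZ$ the event has probability at most $0.27$. After a further shift by $(\mx\vv,0)$, it has probability at most $0.29$. The distance in Lemma~\ref{lem:sim} is therefore at least $0.44$, a contradiction.
\end{proof}

\subsection{Scalar measures}\label{ssec:measures}

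The next lemma is the dual counterpart of Lemma~\ref{lem:scalar}. The parameter $s$ trades sparsity against error.

\begin{lemma}\label{lem:measure}
For every $s>0$ there is an admissible $\mu^{(s)}$, supported on $|t|\le\max\{s,1/s\}$, such that $m_r(\mu^{(s)})=0$ for $2\le r\le8$, and
\[
\norm{\mu^{(s)}}\le16s,\qquad\sum_{r\ge2}\frac{m_r(\mu^{(s)})^2}{r!}\le\frac{Cs}{\Psi'(s)}.
\]
\end{lemma}
\begin{proof}
Bernstein's inequality states that $|P'(0)|\le\frac Da\max_{|t|\le a}|P(t)|$ for polynomials $P$ of degree at most $D$. By the Hahn--Banach and Riesz representation theorems, there is a signed measure $\mu$ on $[-a,a]$ with $\norm{\mu}\le D/a$ and $\int P\,d\mu=P'(0)$ for all such $P$. It is admissible, its moments of orders $2$ through $D$ vanish, and $|m_r(\mu)|\le\norm{\mu}a^r$.

If $s\le1$, take $a=\frac1{2s}$ and $D=8$. The sum in the statement is at most $256s^2e^{1/(4s^2)}\le Cs^4e^{1/s^2}$. By \eqref{eq:Psiprime}, $s/\Psi'(s)\ge s^4e^{1/s^2}/(4e)$.

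If $s>1$, take $a=s$ and $D=\lceil8s^2\rceil\le9s^2$. The sum is at most
\[
81s^2\sum_{r>D}\frac{s^{2r}}{r!}\le81s^2e^{-D}\sum_{r\ge0}\frac{(es^2)^r}{r!}\le81s^2e^{-(8-e)s^2}\le Ce^{-s^2}.
\]
By \eqref{eq:Psiprime}, $s/\Psi'(s)\asymp e^{-s^2}$ in this range.
\end{proof}

We will use dilations of these measures. Given $K>0$ and $s_1,\dots,s_d>0$, define admissible measures by $\int f\,d\mu_j:=K\int f(t/K)\,d\mu^{(s_j)}(t)$. Writing $m_{j,r}:=m_r(\mu^{(s_j)})$, the quantities in \eqref{eq:Vchi} satisfy
\begin{equation}\label{eq:dilate}
V\le16K\sum_j|v_j|s_j,\qquad\chi^2=K^2\sum_{r\ge9}\frac1{r!}\Big\lVert\sum_jv_jm_{j,r}\Big(\frac{\va_j}{K}\Big)^{\otimes r}\Big\rVert_2^2.
\end{equation}

\subsection{The sharp lower bound}

The lower bound in Theorem~\ref{thm:main} needs only the first condition of Definition~\ref{def:regular}. We read off the parameters $s_j$ from the optimality conditions of the Orlicz norm.

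\begin{theorem}[Lower bound]\label{thm:lower}
Suppose that $\norm{\mx}_{\op,k}\le\kappa$, where $\kappa\ge1$, and that $\log d\le k^{1/4}$. Under Model~\ref{model:fixed}, for every $\vl\in\R^d$,
\[
\Risk_k(\mx,\vl)\ge\frac{c\sigma}{\kappa}\,\omega_k(\mx,\vl),
\]
where $c>0$ is universal.
\end{theorem}
\begin{proof}
All constants in this proof are universal. We may assume that $\vl\ne\mathbf 0$ and that the risk is finite. By Lemma~\ref{lem:dual}, there is $\vv\neq\mathbf 0$ with $\ip{\vl}{\vv}=\omega_k(\mx,\vl)$, $\norm{\mx\vv}_2\le1$, and
\[
\max\Big\{\ip{\vg}{\vv}:\sum_j\Psi(g_j)\le k^2\Big\}\le k.
\]
Let $\vg$ attain this maximum. Then $\sum_j\Psi(g_j)=k^2$, and $v_j=\beta\Psi'(g_j)$ for a Lagrange multiplier $\beta>0$. By \eqref{eq:Psiprime},
\[
k\ge\sum_j|v_j||g_j|=\beta\sum_jg_j\Psi'(g_j)\ge\beta k^2,
\]
so $\beta\le1/k$. Let $s_0:=(2\log d)^{-1/2}$ and $s_j:=\max\{|g_j|,s_0\}$. The function $\Psi'$ is increasing, and $s_0\Psi'(s_0)\le1/d$ by \eqref{eq:Psiprime}. Using also Lemma~\ref{lem:Psi}(a), we obtain
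\begin{equation}\label{eq:kkt}
|v_j|\le\frac{\Psi'(s_j)}{k},\qquad\sum_j|v_j|s_j\le2k,\qquad\max\{s_j,1/s_j\}\le\sqrt{3\log d}.
\end{equation}

Take any $R>\Risk_k(\mx,\vl)$, let $\ma$ be as in Lemma~\ref{lem:reduction}, and set $K:=2\kappa$, so that $\norm{\ma/K}_{\op,k}\le1$. By \eqref{eq:dilate} and \eqref{eq:kkt}, $V\le32Kk$. By \eqref{eq:dilate} and Lemma~\ref{lem:tensor},
\[
\frac{\chi^2}{K^2}\le\sum_jv_j^2\sum_{r\ge9}\frac{m_{j,r}^2}{r!}+\sum_{r\ge9}\frac{k^{-r/2}}{r!}\Big(\sum_j|v_j||m_{j,r}|\Big)^2.
\]
Lemma~\ref{lem:measure} and \eqref{eq:kkt} bound the first sum by
\[
\sum_j|v_j|\cdot\frac{\Psi'(s_j)}k\cdot\frac{Cs_j}{\Psi'(s_j)}\le2C.
\]
For the second sum, we have $|m_{j,r}|\le16s_j(3\log d)^{r/2}$. As $\log d\le k^{1/4}$, it is at most
\[
(32k)^2\sum_{r\ge9}\frac1{r!}\Big(\frac{3\log d}{\sqrt k}\Big)^r\le(32k)^2e^3k^{-9/4}\le C.
\]
Thus $\chi\le C\kappa$, and Lemma~\ref{lem:reduction} gives $\omega_k(\mx,\vl)\le C\kappa R$.
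\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove Theorem~\ref{thm:main}.

\subsection{Arbitrary designs}

Using the same measure for every coordinate removes the need for Lemma~\ref{lem:tensor}. To state the result, define the compatibility constant \cite{vdGB09} by
\[
\phi^2:=\inf\Big\{\frac{k\norm{\mx\vh}_2^2}{\norm{\vh_S}_1^2}:|S|\le k,\ \vh\neq\mathbf 0,\ \norm{\vh_{S^c}}_1\le3\norm{\vh_S}_1\Big\}.
\]

\begin{theorem}[Near-optimality of the debiased Lasso]\label{thm:all}
Let $\mx$ have columns of norm at most $1$. Under Model~\ref{model:fixed}, for every $\vl\in\R^d$,
\[
\Risk_k(\mx,\vl)\ge c\sigma\,\omega^\infty_{k/\sqrt{\log k}}(\mx,\vl).
\]
If $\phi>0$, a debiased Lasso has error at most $C\sigma\,\omega^\infty_{k\sqrt{\log d}/\phi^2}(\mx,\vl)$ with probability at least $\frac34$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:dual}, $\omega^\infty_{k/\sqrt{\log k}}(\mx,\vl)=\ip{\vl}{\vv}$ for some $\vv$ with $\norm{\mx\vv}_2\le1$ and $\norm{\vv}_1\le k/\sqrt{\log k}$. The matrix $\ma$ of Lemma~\ref{lem:reduction} has columns of norm at most $K:=2$. Take $s_j=s:=\sqrt{2\log k}$ for all $j$. By \eqref{eq:dilate}, the triangle inequality, and Lemma~\ref{lem:measure},
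\[
V\le32s\norm{\vv}_1\le Ck,\qquad\chi^2\le C\norm{\vv}_1^2e^{-s^2}\le C.
\]
Lemma~\ref{lem:reduction} now gives the lower bound.

The upper bound is the standard analysis, which we recall. Let $\vhth$ minimize $\frac12\norm{\vy-\mx\vth}_2^2+\lambda\norm{\vth}_1$ with $\lambda=6\sqrt{\log d}$, and put $\vh:=\vhth-\vths$ and $S:=\supp(\vths)$. Except with probability $2d^{-3}$, we have $\norm{\mx^\top\vxi}_\infty\le\lambda/2$. Optimality then gives $\norm{\mx\vh}_2^2+\lambda\norm{\vh_{S^c}}_1\le3\lambda\norm{\vh_S}_1$, so $\norm{\vh}_1\le12\lambda k/\phi^2$. The estimator $\ip{\vl}{\vhth}+\ip{\vw}{\vy-\mx\vhth}$ has error $\ip{\vw}{\vxi}+\ip{\vl-\mx^\top\vw}{\vh}$. Apply H\"older's inequality and choose the best $\vw$.
\end{proof}

\section{Dense Functionals and \texorpdfstring{$\ell_\infty$}{L-inf} Recovery}

We now evaluate the formula. Section~\ref{ssec:det} treats general regular designs, and Section~\ref{ssec:gauss} treats Gaussian ones.

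\subsection{Regular designs}\label{ssec:det}

In this subsection, $\mx$ is $(k,\kappa,\gamma)$-regular and $\log d\le k^{\gamma/8}$.

\begin{corollary}\label{cor:dense}
If $\vl\in\{\pm1\}^d$ is at Euclidean distance at least $\frac12\sqrt d$ from the row space of $\mx$, then \eqref{eq:dense} holds.
\end{corollary}
\begin{proof}
Let $t>0$ solve $\Psi(t)=k^2/d$, so that $t^2\asymp\log(e+k^2/d)/\log(e+d/k^2)$. Taking $\vw=\mathbf 0$ gives $\omega_k(\mx,\vl)\le k/t$. By \eqref{eq:Psiprime}, $\Psi(s)/s^2$ is increasing on $s>0$, so $s^2\le t^2+t^2\Psi(s)/\Psi(t)$ for all $s$. Summing over coordinates shows that $\norm{\vg}_2\le t\sqrt{2d}\norm{\vg}_{\Psi,k}$ for all $\vg$. Applying this to $\vg=\vl-\mx^\top\vw$ gives $\omega_k(\mx,\vl)\ge k/(3t)$. Now use Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

For a fixed sign vector and a Gaussian design with $d\ge2n$, the distance condition holds with high probability. By comparison, the error for $\mx=\id_d$ stops growing at $\sigma\sqrt d$ once $k\ge\sqrt d$.

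For $\ell_\infty$ recovery, we run Algorithm~\ref{alg:main} on each $\ve_i$ with $p:=\lceil\log(4d)\rceil$. A union bound gives
\begin{equation}\label{eq:linf}
\Risk_k^\infty(\mx)\le C\sigma\max_{i\in[d]}\min_{\vw}\Big\{\sqrt{\log d}\,\norm{\vw}_2+k\norm{\ve_i-\mx^\top\vw}_{\Psi,k/p^3}\Big\}.
\end{equation}

\begin{corollary}\label{cor:linf}
Let $\bar\omega:=\max_i\omega_k(\mx,\ve_i)$. Then
\[
\sigma\big(\sqrt{\log d}+\bar\omega\big)\lesssim\Risk_k^\infty(\mx)\lesssim\sigma\bar\omega\sqrt{\log d}.
\]
If also $\mx\mx^\top\succeq\frac d{\kappa n}\id_n$ and $n\le k^2/\log^2d$, then $\Risk_k^\infty(\mx)\lesssim\sigma(\sqrt{\log d}+\bar\omega\log\log d)$.
\end{corollary}
\begin{proof}
The lower bound combines Theorem~\ref{thm:lower} with Fano's inequality for the $d$ signals $c\sigma\sqrt{\log d}\,\ve_i$. By Lemma~\ref{lem:Psi}(b), $\norm{\cdot}_{\Psi,k/p^3}\le C\log\log d\cdot\norm{\cdot}_{\Psi,k}$, so \eqref{eq:linf} gives the first upper bound. Under the extra assumptions, $n\le d$. For $\vg=\ve_i-\mx^\top\vw$, Lemma~\ref{lem:Psi}(a) then gives
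\[
\norm{\vw}_2\le\sqrt{\frac{\kappa n}d}\big(1+\sqrt d\norm{\vg}_\infty\big)\le C+\frac{Ck}{\sqrt{\log d}}\norm{\vg}_{\Psi,k}.
\]
Substituting this into \eqref{eq:linf} gives the second upper bound.
\end{proof}

\subsection{Gaussian designs}\label{ssec:gauss}

In this subsection, $\mx$ has i.i.d.\ $\Nor(0,\frac1n)$ entries, and
\begin{equation}\label{eq:regime}
k^{1+3\gamma}\le n\le d/2,\qquad\log d\le k^{\gamma/8}.
\end{equation}
By Proposition~\ref{prop:rip}, with probability at least $0.999$ the matrix $\mx$ is $(k,2,\gamma)$-regular and has $\norm{\vx_i}_2^2\in[\frac12,2]$ for all $i$. We include this event in the events below. For $q>0$, define $\Lambda_q$ by \eqref{eq:Lambda} with $q$ in place of $k$.

\begin{lemma}\label{lem:gauss-upper}
Fix $q>0$. With probability at least $0.99$, for every $i\in[d]$ there is $\vw$ with $\norm{\vw}_2\le4$ and $\norm{\ve_i-\mx^\top\vw}_{\Psi,q}\le C\Lambda_q/\sqrt n$.
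\end{lemma}
\begin{proof}
First take $\vw=\vx_i/\norm{\vx_i}_2^2$. Then $\vg=\ve_i-\mx^\top\vw$ has $g_i=0$, and $g_j=Z_j/(\sqrt n\norm{\vx_i}_2)$ for $j\neq i$, where the $Z_j$ are independent standard Gaussians. Let $a:=20+2\max\{0,\log(d/q^2)\}$. Since $a^2/Z^2+Z^2/16\ge a/2$, we have $\Psi(Z/a)\le\exp(Z^2/8-a/2)$, and so $\E\Psi(Z/a)^2\le2e^{-a}$. Therefore $\sum_{j\ne i}\Psi(Z_j/a)$ has mean at most $q^2/2$ and variance at most $2e^{-20}q^4/d$. By Chebyshev's inequality and a union bound,
\[
\norm{\vg}_{\Psi,q}\le a\sqrt{2/n}
\]
for all $i$, except with probability $8e^{-20}$. This settles the case $d\ge q^2$.

If $d<q^2$, we also consider a second choice of $\vw$. By Proposition~\ref{prop:rip}, with probability at least $0.999$ the matrix $\mx$ is $(\frac12,s)$-RIP for some $s\ge cn/\log(ed/n)$. Split any $\vv$ into blocks $\vv^{(0)},\vv^{(1)},\dots$ of $s$ coordinates, in decreasing order of magnitude. Then $\sum_{l\ge1}\norm{\vv^{(l)}}_2\le\norm{\vv}_1/\sqrt s$, so
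\[
|v_i|\le\norm{\vv^{(0)}}_2\le2\norm{\mx\vv}_2+2\norm{\vv}_1/\sqrt s.
\]
By Lemma~\ref{lem:dual}, some $\vw$ has $\norm{\vw}_2+\sqrt s\norm{\ve_i-\mx^\top\vw}_\infty\le4$. Also, $\norm{\cdot}_{\Psi,q}\le\norm{\cdot}_\infty/\sqrt{\log(q^2/d)}$, since $\Psi(t)\le e^{t^2}$. The better of the two choices gives
\[
\norm{\ve_i-\mx^\top\vw}_{\Psi,q}^2\le\frac Cn\min\Big\{1,\frac{\log(ed/n)}{\log(q^2/d)}\Big\}\le\frac{2C}n\cdot\frac{\log(ed/n)}{\log(eq^2/n)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gauss-lower}
With probability at least $0.99$, we have $\omega_k(\mx,\ve_i)\ge c(1+k\Lambda_k/\sqrt n)$ for every $i\in[d]$.
\end{lemma}
\begin{proof}
Consider any $\vw$, and let $\vg=\ve_i-\mx^\top\vw$. If $\norm{\vw}_2\le\frac14$, then $|g_i|\ge\frac12$, and Lemma~\ref{lem:Psi}(a) gives $k\norm{\vg}_{\Psi,k}\ge ck/\sqrt{\log k}$. By \eqref{eq:regime} this exceeds the claimed bound. So assume $\norm{\vw}_2>\frac14$, which accounts for the constant term.

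Let $N:=2n$ if $d<k^2$, and $N:=\lceil k\sqrt d\rceil$ otherwise. If $N<2n$, then $d\ge k^2$ and $k\Lambda_k/\sqrt n\le C(k^2/d)^{1/4}\log(ed/k^2)\le C$, so we are done. We may therefore assume $2n\le N\le d$.

Let $\norm{\cdot}_{[N]}$ be the average of the $N$ largest magnitudes of the entries of a vector. This is a norm, and it is at most $N^{-1/2}\norm{\cdot}_2$. Gordon's inequality \cite{Gor85} gives
\[
\E\min_{\norm{\vw}_2=1}\norm{\sqrt n\,\mx^\top\vw}_{[N]}\ge\E\norm{\vZ}_{[N]}-\sqrt{n/N}.
\]
We have $\E\norm{\vZ}_{[N]}\ge\sqrt{2/\pi}>0.79$, while $\sqrt{n/N}<0.71$. Taking maxima over $N$ disjoint blocks also shows $\E\norm{\vZ}_{[N]}\ge c\sqrt{\log(ed/N)}$. The minimum above is an $N^{-1/2}$-Lipschitz function of $\sqrt n\mx$. By Gaussian concentration, it is at least $c\sqrt{\log(ed/N)}$ with probability at least $0.999$. Since $\norm{\ve_i}_{[N]}=1/N$, on this event
\[
\norm{\vg}_{[N]}\ge c\sqrt{\log(ed/N)/n}
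\]
for all $i$ and all $\vw$ with $\norm{\vw}_2>\frac14$.

By Jensen's inequality, the ratio $t:=\norm{\vg}_{[N]}/\norm{\vg}_{\Psi,k}$ satisfies $N\Psi(t)\le k^2$. If $d<k^2$, then $t^2\le\log(ek^2/n)$ by Lemma~\ref{lem:Psi}(a), and $\log(ed/N)\ge\frac12\log(ed/n)$. If $d\ge k^2$, then $t^{-2}\ge\max\{1,\log(N/k^2)\}\ge c\Lambda_k$, and $\log(ed/N)\ge c\Lambda_k$. In both cases $\norm{\vg}_{\Psi,k}\ge c\Lambda_k/\sqrt n$.
\end{proof}

\begin{theorem}[Gaussian designs]\label{thm:gaussian}
Let $\mx$ have i.i.d.\ $\Nor(0,\frac1n)$ entries, and assume \eqref{eq:regime}. With probability at least $0.9$ over $\mx$,
\[
\Risk_k(\mx,\ve_i)\asymp\sigma\Big(1+\frac{k\Lambda_k}{\sqrt n}\Big)\quad\text{for all }i\in[d],
\]
and, provided that $d\notin[k^2/\log^7d,\ k^2\log d]$,
\[
\Risk_k^\infty(\mx)\asymp\sigma\Big(\sqrt{\log d}+\frac{k\Lambda_k}{\sqrt n}\Big).
\]
For $d$ in the excluded range, the lower bound on $\Risk_k^\infty(\mx)$ still holds, and the upper bound holds with $\Lambda_k\log\log d$ in place of $\Lambda_k$.
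\end{theorem}
\begin{proof}
Lemma~\ref{lem:gauss-upper} with $q=k$ and Lemma~\ref{lem:gauss-lower} show that $\omega_k(\mx,\ve_i)\asymp1+k\Lambda_k/\sqrt n$. Theorems~\ref{thm:upper} and~\ref{thm:lower} then give the first claim, and Corollary~\ref{cor:linf} gives the lower bound on $\Risk_k^\infty(\mx)$.

For the upper bound, combine \eqref{eq:linf} with Lemma~\ref{lem:gauss-upper} at $q=k/p^3$. It remains to check that $\Lambda_q\le C\Lambda_k$. If $d>k^2\log d$, then $\Lambda_q=\Lambda_k+6\log p$ and $\Lambda_k\ge\log\log d$. If $d<k^2/\log^7d$, then $d<q^2$ and $\log(k^2/n)\ge7\log\log d$, so
\[
\log(eq^2/n)=\log(ek^2/n)-6\log p\ge c\log(ek^2/n).
\]
In the excluded range, use Lemma~\ref{lem:gauss-upper} at $q=k$ together with Lemma~\ref{lem:Psi}(b).
\end{proof}

\end{document}
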